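\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{{\mathbb R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\spa}{\operatorname{span}}
\newcommand{\relint}{\operatorname{relint}}

\begin{document}

\title{On the structure of tight topological surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a convex body in $\R^d$, $d\geq5$, whose one-skeleton can be embedded in a closed surface is either a polytope or the convex hull of a Veronese surface in $\R^5$. It follows that a tight topological immersion of a closed surface which spans $\R^d$, $d\geq5$, is either a Veronese embedding or has a polytope as its convex hull. In particular, the Heawood bound on the codimension of tight polyhedral surfaces holds for all tight topological surfaces, as has been conjectured. The proof starts from the covering of singular sets of convex functions by DC surfaces.
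\end{abstract}

\maketitle

\section{Introduction}
Kuiper \cite{Ku62} proved that a smooth tight closed surface spans an affine space of dimension at most five, and that only the Veronese surface attains this bound. Banchoff \cite{Ba65} then found tight polyhedral surfaces of arbitrarily high codimension. For a tight polyhedral surface $M$ spanning $\R^d$, the dimension is restricted by the Heawood inequality
\begin{equation}\label{heawood}
d\leq\tfrac12\bigl(5+\sqrt{49-24\chi(M)}\bigr),
\end{equation}
see \cite{Ba65,Ba74,Kh80}.

Tightness makes sense without any regularity. Let $M$ be a closed connected surface. A \emph{topological immersion} is a continuous, locally injective mapping $f:M\to\R^d$. It is \emph{substantial} if $f(M)$ lies in no hyperplane, and \emph{tight} if the preimage of each closed half-space is connected. This leads to the question: \emph{Do topological immersions give anything in high codimension beyond the smooth and the polyhedral examples?}

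It has been conjectured that \eqref{heawood} holds for all substantial tight topological immersions and, more strongly, that $\conv f(M)$ is a polytope whenever $d\geq6$. We refer to the surveys \cite{Ku80,BK97} for this problem. (There is also unpublished work of Pohl on it, which we have not seen.) Tight spheres are convex surfaces, see \cite{Ku80}. The closest earlier result is the theorem of Kuiper and Pohl \cite{KP77}: a tight topological embedding of the projective plane spans at most $\R^5$, and in $\R^5$ it is the Veronese surface or Banchoff's polyhedron with six vertices. To our knowledge, the conjecture was open already for the torus. We prove it for all surfaces, and settle the case $d=5$ as well.

\paragraph{\em One-skeleta of convex bodies}
The one-skeleton of a convex body is the union of its extreme points and edges. Our main result (Theorem~\ref{main}) says that if $d\geq5$ and the one-skeleton of a convex body $K\subset\R^d$ admits a continuous injection into a closed surface, then $K$ is a polytope or the convex hull of a Veronese surface. This fails for $d=4$, since the one-skeleton of a product of two discs is a torus.

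\paragraph{\em Tight surfaces}
A tight surface contains the one-skeleton of its convex hull. So the Veronese surface is the only tight topological surface spanning $\R^d$, $d\geq5$, whose convex hull is not a polytope, and \eqref{heawood} follows (Theorem~\ref{tight}). For example, a tight topological torus spans at most $\R^6$, and a tight topological Klein bottle at most $\R^5$.

Our first step has a parallel in the paper of Pokorn\'y, Rataj and Zaj\'\i\v cek \cite{PRZ} on WDC sets. They obtain the structure of a nonsmooth set by covering singular sets of convex functions with DC surfaces and combining this with a lemma on connecting curves. We apply such a covering (Theorem~\ref{cover}) to the support function of $K$. It shows that almost every segment of normal vectors exposes only points and edges, and this provides connecting curves in the one-skeleton (Section~\ref{S:sing}). Such curves were first constructed by Larman and Rogers \cite{LR70,LR71}. Everything else is deduced from the way they have to lie in a surface. In Section~\ref{S:ess} we show that $K$ is a polytope unless infinitely many of its two-dimensional faces have homologically nontrivial boundaries. Infinite families of such faces are studied in Section~\ref{S:pencil}. These boundaries are Kuiper's top-cycles, and the idea of recognizing the Veronese surface by showing that they are conics comes from \cite{Ku62,KP77}.

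\section{Preliminaries}
\subsection{Convex sets}
Let $K$ be a compact convex set. By $\partial K$ we denote its relative boundary. A \emph{face} of $K$ is a convex subset $F$ which contains each segment of $K$ whose relative interior meets $F$. Faces need not be exposed. An \emph{edge} is a face of dimension one, and the \emph{skeleton} $S(K)$ is the union of all faces of dimension at most one. Intersections of faces and faces of faces are faces, and $S(F)=S(K)\cap F$ for each face $F$. Two different $2$-faces meet in an edge, in an extreme point, or not at all. We use the following standard facts, cf.\ \cite{Sch14}.
\begin{enumerate}
\item[(F1)] Each convex subset of $\partial K$ lies in a proper exposed face. In particular, maximal proper faces are exposed.
\item[(F2)] Let $H$ be a hyperplane, $E\neq\varnothing$ a face of $K\cap H$, and $G$ the smallest face of $K$ containing $E$. Then $G\cap H=E$, $\relint E\subset\relint G$ and $\dim G\leq\dim E+1$.
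\item[(F3)] An extreme point has a neighbourhood basis in $K$ consisting of \emph{caps}, i.e., of sets $K\cap\{\ell>0\}$ with $\ell$ affine.
\end{enumerate}

A \emph{Veronese surface} is a subset of $\R^5\subset\mathbb P(\R^6)$ of the form $\{[L(v\otimes v)]:0\neq v\in\R^3\}$, where $L:\operatorname{Sym}^2\R^3\to\R^6$ is an isomorphism. The lines of $\mathbb P(\R^3)$ correspond to conics on it. Its convex hull is the projectivized cone of positive semidefinite matrices. So the skeleton of the hull is the surface itself, and the boundary of the hull is the union of the plane discs bounded by these conics.

\subsection{Graphs in surfaces}
By $M$ we always denote a closed connected surface. Homology is taken with coefficients in $\mathbb Z_2$. A finite graph $\Gamma\neq\varnothing$ topologically embedded in $M$ is a subcomplex of a triangulation, see \cite{MT01}. By duality, the number of components of $M\setminus\Gamma$ is
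\begin{equation}\label{dual}
1+\dim\ker\bigl(H_1(\Gamma)\to H_1(M)\bigr).
\end{equation}
By Euler's formula, if the complete bipartite graph $K_{3,k}$ is a minor of $\Gamma$, then
\begin{equation}\label{bip}
k\leq 6-2\chi(M).
\end{equation}
Similarly, if the complete graph $K_{d+1}$ embeds in $M$, then \eqref{heawood} holds.

\section{Singular sets of convex functions and paths in the skeleton}\label{S:sing}
A \emph{DC surface} of dimension $k$ in $\R^n$ is the graph, over a $k$-dimensional subspace, of a Lipschitz mapping whose components are differences of convex functions. For $k=0$ it is a point. We need two known results. The first is due to Zaj\'\i\v cek; see \cite[Proposition~5.1]{PRZ} for a quantitative version with finite coverings.

\begin{theorem}[\cite{Za79}]\label{cover}
Let $h$ be a convex function on $\R^n$, $n\geq2$. The set of points at which the subdifferential of $h$ has dimension at least two is contained in a countable union of DC surfaces of dimension $n-2$.
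\end{theorem}

\begin{theorem}[\cite{ELR70}]\label{elr}
Let $K\subset\R^n$ be a convex body, $n\geq2$. Then almost no direction is parallel to a segment in $\partial K$.
\end{theorem}

The next proposition is a variant of the results of \cite{LR70,LR71}.

\begin{proposition}\label{path}
Let $K$ be a compact convex set and $g$ an affine function. Then $S(K)\cap\{g>0\}$ is path connected. In particular, so is $S(K)$.
\end{proposition}
\begin{proof}
We may suppose that $K\subset\R^n$, $n\geq2$. Let $h$ be the support function of $K$. Its subdifferential at $\xi$ is the face $K_\xi$ on which $p\mapsto\xi\cdot p$ is maximal. By Theorem~\ref{cover}, almost every line of any given direction misses the set $\{\xi:\dim K_\xi\geq2\}$. Further, $\nabla h$ has locally bounded variation, so its restriction to almost every such line has locally finite essential variation, see \cite[\S\S5.10, 6.3]{EG92}.

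Thus almost every pair $(\xi,\eta)$ has the following properties, where $\xi_t=(1-t)\xi+t\eta$, $0\leq t\leq1$. The function $h$ is differentiable at $\xi$ and $\eta$, each $K_{\xi_t}$ lies in $S(K)$, and $t\mapsto\nabla h(\xi_t)$ agrees almost everywhere with a function of bounded variation. Call such a pair good. The one-sided limits of this function at $t$ belong to $K_{\xi_t}$. Filling its jumps with segments, we obtain a path in $\bigcup_tK_{\xi_t}\subset S(K)$ from $y=\nabla h(\xi)$ to $\nabla h(\eta)$. If $p\in K_{\xi_t}$, then $\xi_t\cdot p\geq\xi_t\cdot y$ and $\xi\cdot p\leq\xi\cdot y$. Hence
\begin{equation}\label{mon}
\eta\cdot p\geq\eta\cdot y\quad\text{for all points $p$ of the path.}
\end{equation}

Let $\Omega$ be the set of all $\xi$ for which $(\xi,\eta)$ is good for almost all $\eta$. It has full measure. Let $\xi,\xi'\in\Omega$ and let $g$ be positive at $\nabla h(\xi)$ and $\nabla h(\xi')$. Choose $\eta$ such that $(\xi,\eta)$ and $(\xi',\eta)$ are good. If $\eta$ is close enough to $\nabla g$, both paths stay in $\{g>0\}$ by \eqref{mon}. So any two points of $\nabla h(\Omega)$ which lie in a cap can be joined by a path in the skeleton within that cap. Since $\Omega$ is dense, each nonempty cap contains a point of $\nabla h(\Omega)$.

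Now let $x$ be an extreme point with $g(x)>0$. By (F3), there are caps $K\cap\{g>0\}\supset U_1\supset U_2\supset\cdots$ which contain $x$ and whose diameters tend to zero. Choose $y_k\in U_k\cap\nabla h(\Omega)$ and join $y_k$ to $y_{k+1}$ in $S(K)\cap U_k$. Together with $x$, these paths form a path from $y_1$ to $x$. Finally, a point of an edge at which $g>0$ can be moved along the edge to an endpoint without decreasing $g$.
\end{proof}

We say that a compact set $\Gamma\subset K$ \emph{cuts} $K$ if there are extreme points $y,y'\notin\Gamma$ which cannot be joined by a path in $S(K)\setminus\Gamma$. The first part of the following lemma is Balinski's argument \cite{Bal61}.

\begin{lemma}\label{cut}
Let $K\subset\R^n$ be a convex body cut by $\Gamma$, and let $y,y'$ be as above.
\begin{enumerate}
\item[{\rm(i)}] If $g\neq0$ is affine and vanishes on $\Gamma$, then $g(y)g(y')<0$, and $g$ vanishes at no extreme point outside $\Gamma$. In particular, $\dim\aff\Gamma\geq n-1$ and no proper face contains $\Gamma$.
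\item[{\rm(ii)}] If $H=\aff\Gamma$ is a hyperplane, then $K\cap H=\conv\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Suppose that $g(y)g(y')\geq0$. Changing the sign of $g$ if necessary, we have $g(y),g(y')\geq0$ and $g(w)>0$ for some extreme point $w$. By (F3) there is an affine $\ell$ with $\ell(y)>0$ and $\ell\leq0$ on $\Gamma$. For small $\ep>0$, the set $\{g+\ep\ell>0\}$ contains $y$ and $w$ and misses $\Gamma$. By Proposition~\ref{path}, $y$ can be joined to $w$ in $S(K)\setminus\Gamma$. The same holds for $y'$, a contradiction.

Any extreme point outside $\Gamma$ can replace one of $y,y'$, so $g$ does not vanish there. If $\dim\aff\Gamma\leq n-2$, we could choose $g$ with $g(y)=0$. If $\Gamma$ lay in a proper face, we could choose $g\geq0$ on $K$.

(ii) Let $H=\{g=0\}$ with $g(y)>0$, and let $\ell\leq0$ on $\Gamma$ be affine. For each $t\in\R$, the set $S(K)\cap\{\ell+tg>0\}$ is empty or lies in one path component of $S(K)\setminus\Gamma$. If it were never empty, this component would be a locally constant, hence constant, function of $t$. But the set contains $y$ for large $t$, and $y'$ for large $-t$. So $\ell+tg\leq0$ on $K$ for some $t$, and $\ell\leq0$ on $K\cap H$.
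\end{proof}

\section{Essential faces}\label{S:ess}
\begin{notation}\label{standing}
In Sections~\ref{S:ess} and \ref{S:pencil}, $K\subset\R^d$ is a convex body, $d\geq5$, $S=S(K)$, and $\iota:S\to M$ is a continuous injection. Then $\iota$ embeds each compact subset of $S$, and we omit it from the notation. The boundary $\partial F$ of a $2$-face $F$ is a simple closed curve in $M$. We call $F$ \emph{essential} if $[\partial F]\neq0$ in $H_1(M)$. Two essential faces are \emph{homologous} if their boundaries are.
\end{notation}

\begin{lemma}\label{few}
There is a number $c$ such that each face of dimension at least two is contained in at most $c$ faces of $K$.
\end{lemma}
\begin{proof}
Let $E$ be such a face, and let $G_1,\dots,G_k$ be different faces which are minimal among those strictly containing $E$. Then $G_i\cap G_j=E$ for $i\neq j$. By (F1) there are affine functions $g_i$ vanishing on $E$ and positive on $G_i\setminus E$. Choose $w_i\in S(G_i)\setminus E$ and, by (F3), three disjoint nonempty caps $U_s=E\cap\{\ell_s>0\}$ of $E$.

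Apply Proposition~\ref{path} to $G_i$ and $g_i+\ep\ell_s$ with a small $\ep>0$, and stop the resulting path when it first meets $E$. We obtain an arc in $S(G_i)$ from $w_i$ to a point $z_{is}\in U_s$ which has no other point in $E$. For fixed $i$, the union of these three arcs contains a tree with leaves $z_{i1},z_{i2},z_{i3}$. For fixed $s$, the points $z_{1s},\dots,z_{ks}$ lie on a finite tree in $S\cap U_s$, again by Proposition~\ref{path}. The union of all these trees has $K_{3,k}$ as a minor. So $k\leq6-2\chi(M)$ by \eqref{bip}, and we can take $c=(7-2\chi(M))^d$.
\end{proof}

\begin{lemma}\label{iness}
Only countably many $2$-faces are not essential. Each proper face of dimension at least three contains an essential face.
\end{lemma}
\begin{proof}
Let $F$ be a $2$-face which is not essential. Then $M\setminus\partial F$ has two components. By Lemma~\ref{cut}~(i), one of them, say $A_F$, contains no extreme point. If $A_F$ met an edge, it would contain its relative interior. Both endpoints would then lie in $\partial F$, and so would the whole edge, which is absurd. Thus $A_F\cap S=\varnothing$. The sets $A_F$ are open and connected, and their boundaries are different subsets of $S$. So they are pairwise disjoint, and the first assertion follows.

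Let $G$ be a proper face with $\dim G\geq3$, and let $w\notin G$ be an extreme point. Project $G$ repeatedly along directions given by Theorem~\ref{elr}, until a three-dimensional body is reached. The preimage $\Sigma\subset G$ of the boundary of this body projects injectively. So $\Sigma$ is a topological $2$-sphere and a union of faces of dimension at most two. The relative interiors of its $2$-faces are open in $\Sigma$, and their complement is the compact set $\Sigma\cap S$. Since $\iota(\Sigma\cap S)\neq M$, there is a $2$-face $F_0\subset\Sigma$.

Suppose that no $2$-face in $\Sigma$ is essential, and choose $p\in A_{F_0}$. As $M\setminus\{p,w\}$ is an absolute neighbourhood retract, $\iota|_{\Sigma\cap S}$ extends to a continuous mapping of a neighbourhood $O$ of $\Sigma\cap S$ in $\Sigma$ into $M\setminus\{p,w\}$. Cover $\Sigma\setminus O$ by the relative interiors of finitely many $2$-faces $F_0,\dots,F_k$. The cycle $\sum\partial F_i$ bounds in $O$, hence in $M\setminus\{p,w\}$. It also bounds the chain $\sum\overline{A_{F_i}}$, which covers $p$ once and misses $w$. We obtain a $2$-cycle in $M$ with different local degrees at $p$ and $w$, a contradiction.
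\end{proof}

\begin{proposition}\label{finite}
If there are only finitely many essential faces, then $K$ is a polytope.
\end{proposition}
\begin{proof}
By Lemmas~\ref{few} and \ref{iness}, $K$ has finitely many faces of dimension at least three. It suffices to show that those of dimension $d-1$ cover $\partial K$. If they do not, some nonempty open subset of $\partial K$ is covered by $S$ and countably many $2$-faces. We may take this subset to be a graph over an open ball $B\subset\R^{d-1}$. The $2$-faces project into countably many two-dimensional planes. Since $d-1\geq4$, for almost every $m$-tuple of points of $B$ the segments joining them miss these planes and meet only at their endpoints. So $S$, and hence $M$, contains the complete graph $K_m$ for every $m$, which is impossible.
\end{proof}

\section{Infinite families of essential faces}\label{S:pencil}
\subsection{Pencils}
We say that two different homologous essential faces $F,F'$ form a \emph{separating pair} if both components of $M\setminus(\partial F\cup\partial F')$ contain an extreme point. (There are exactly two components by \eqref{dual}.) In this case $F\cup F'$ cuts $K$.

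\begin{lemma}\label{join}
Let $F,F'$ be a separating pair with $F\cap F'\neq\varnothing$. Then $d=5$, $F\cap F'$ is a point $x$, and $H=\aff(F\cup F')$ is a hyperplane. Moreover:
\begin{enumerate}
\item[{\rm(i)}] If $E\subset F$ and $E'\subset F'$ are faces not containing $x$, then $\conv(E\cup E')$ is a face of $K\cap H$.
\item[{\rm(ii)}] Let $a\in F$ and $b\in F'$ be extreme points different from $x$ such that $[a,b]$ is not an edge of $K$. Then the smallest face $D(a,b)$ containing $a$ and $b$ is an essential $2$-face which meets $H$ in $[a,b]$. The two open arcs of its boundary from $a$ to $b$ lie in different components of $M\setminus(\partial F\cup\partial F')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\dim H\leq4$, Lemma~\ref{cut} shows that $d=5$, that the planes of $F$ and $F'$ meet in a single point, and that $K\cap H=\conv(F\cup F')$.

Identify $p\in\R^5$ with $(p,1)\in\R^6$ and pass to the cones over the faces. Suppose that $e+e'=(u+u')+(v+v')$, where $e,e'$ lie in the cones over $E,E'$, the vectors $u,v$ in the cone over $F$, and $u',v'$ in the cone over $F'$. Then $e=u+v+tx$ and $e'=u'+v'-tx$ for some $t\in\R$. If $t>0$ then $x\in E$, and if $t<0$ then $x\in E'$. So $t=0$, and (i) follows.

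In (ii), the segment $[a,b]$ is a face of $K\cap H$ by (i). By (F2), $D=D(a,b)$ is a $2$-face with $D\cap H=[a,b]$, and the two arcs lie on opposite sides of $H$. By Proposition~\ref{path} and Lemma~\ref{cut}~(i), the parts of $S$ on the two sides of $H$ lie in different components of $M\setminus(\partial F\cup\partial F')$. So $\partial D$ crosses $\partial F$ at $a$, which is their only common point. Hence $D$ is essential.
\end{proof}

\begin{definition}
A \emph{pencil} is an infinite family of homologous essential faces, any two of which have the same intersection $\sigma$. We call $\sigma$ (which may be empty) the \emph{centre}, and the sets $\partial F\setminus\sigma$ the \emph{petals}. A pencil is \emph{sparse} if any two members form a separating pair and no edge of $K$ joins two different petals.
\end{definition}

\begin{lemma}\label{cyclic}
The boundaries of any $m\geq2$ members of a pencil divide $M$ into $m$ regions. Each petal borders two of the regions, and the graph with the regions as vertices and the petals as edges is a circuit. Every pencil contains a sparse pencil.
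\end{lemma}
\begin{proof}
The number of regions is given by \eqref{dual}. Deleting a petal lowers it, so each petal borders two different regions. The graph is connected, since $M\setminus\sigma$ is. It has $m$ vertices and $m$ edges, hence exactly one circuit. Every edge lies on this circuit, because the boundary of an essential face does not separate $M$.

Call two members neighbours if all other petals of the pencil lie in one component of the complement of their boundaries. The first part with $m=4$ shows that a member has at most two neighbours. So there is an infinite subfamily containing no two neighbours. Any two of its petals are opposite in the cyclic order of some four petals of the original pencil. As each petal contains an extreme point, the two members form a separating pair. The relative interior of an edge joining the two petals would miss all members. So it would lie in a region bordered by two opposite petals, and there is no such region.
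\end{proof}

\begin{lemma}\label{exist}
{\rm(i)} Each infinite family of essential faces with a common point contains a pencil.

{\rm(ii)} If $K$ has infinitely many essential faces, then there exists a pencil.
\end{lemma}
\begin{proof}
The group $H_1(M)$ is finite, so in both parts we may start with an infinite family of homologous faces.

(i) If infinitely many members share an edge, they form a pencil. Otherwise the common point $x$ is extreme. Each member has at most two edges at $x$, and so it meets all but finitely many other members only in $x$. A pencil can now be chosen inductively.

(ii) By (i), we may suppose that each point lies in only finitely many essential faces. By Ramsey's theorem, it suffices to exclude an infinite family of homologous essential faces any two of which meet. Each member of such a family has infinitely many extreme points.

We first find a separating pair in the family. Choose members $F_1,\dots,F_5$ successively, so that each new one misses the pairwise intersections of the earlier ones, and also all edges of the earlier ones which meet these intersections. At each step this excludes only finitely many members. The four sets $F_i\cap F_5$, $i\leq4$, are disjoint points or edges in $\partial F_5$, so two of them are not joined by an edge of $F_5$. After renumbering, we have members $F_1,F_2,F_3$ such that no edge of one of them joins the other two.

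Suppose that no two of these form a separating pair. For $\{i,j,l\}=\{1,2,3\}$, let $R_l$ be a component of $M\setminus(\partial F_i\cup\partial F_j)$ without extreme points. An edge of $F_l$ meeting $R_l$ would join $F_i$ and $F_j$. So $R_l$ misses $\partial F_l$ and is a component of the complement of all three curves. The mod~$2$ boundary of $R_l$ is $\partial F_i+\partial F_j$. Thus $R_1,R_2,R_3$ are different and their sum is a $2$-cycle, which means that there is no other component. So all extreme points lie in $F_1\cup F_2\cup F_3$. Then any other member has at most six extreme points, a contradiction.

Let now $F,F'$ be a separating pair in the family, and choose three extreme points $a\in F\setminus F'$. Each of them lies in finitely many essential faces. By Lemma~\ref{join}~(ii), each of them is therefore joined by an edge to all but finitely many extreme points of $F'$. This contradicts \eqref{bip}.
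\end{proof}

\subsection{Pencils with empty centre}

\begin{lemma}\label{twist}
Let $F_-,F,F_+$ be members of a pencil with empty centre. Suppose that the two regions of $M\setminus(\partial F_-\cup\partial F\cup\partial F_+)$ bordered by $\partial F$ are annuli. Then some proper face of $K$ contains $F$ and meets $F_-\cup F_+$.
\end{lemma}
\begin{proof}
Suppose not. Fix $a\in F_-$ and consider the affine functions $g$ with $g|_F=0$ and $g(a)=1$. They form an affine space of dimension $d-3\geq2$. Let $C$ be the set of those which are nonnegative on $K$, and $U$ the open convex set of those which are positive on $F_-\cup F_+$. By our assumption, each nonzero affine function which vanishes on $F$ and is nonnegative on $K$ is positive on $F_-\cup F_+$. So $C$ is a nonempty compact convex subset of $U$, and $U\setminus C$ is connected.

For $g\in U\setminus C$, the set $S\cap\{g<0\}$ is nonempty and path connected, and it misses the three curves. So it lies in one of the three regions. This region $R$ is a locally constant function of $g$, hence it does not depend on $g$. Choose $g',g''\in U\setminus C$ such that the segment between them meets $C$. After multiplying them by positive constants, we have $g'+g''\geq0$ on $K$. Choose $w',w''\in S\cap R$ with $g'(w')<0$ and $g''(w'')<0$.

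Fix $o\in\relint F$. For a unit vector $\theta$ parallel to $F$, put $\ell_\theta(p)=\theta\cdot(p-o)$, and let $p_\theta$ be the point of $\partial F$ in the direction $\theta$ from $o$. For a small $\ep>0$ and all $\theta$, the path connected sets
$$P'_\theta=S\cap\{g'-\ep\ell_\theta<0\},\qquad P''_\theta=S\cap\{g''+\ep\ell_\theta<0\}$$
are disjoint and miss $F_-\cup F_+$. Each of them meets $\partial F$ in an arc. The first contains $w'$ and $p_\theta$, the second $w''$ and $p_{-\theta}$. In particular, $R$ is bordered by $\partial F$. So we can embed the annulus $\overline R$ in the closed unit disc of $\mathbb C$, with $\partial F$ as the unit circle.

Join $w'$ to $p_\theta$ by a path $\alpha$ in $P'_\theta\cap\overline R$: follow any path in $P'_\theta$ until it meets $\partial F$, and then continue along $\partial F$. Similarly, join $w''$ to $p_{-\theta}$ by a path $\beta$ in $P''_\theta\cap\overline R$. Let $\omega(\theta)$ be the increment of the argument of $\alpha(t)-\beta(t)$, $0\leq t\leq1$. Another choice of $\alpha$ changes $\omega(\theta)$ by the winding number of a loop in the closed disc about the boundary point $p_{-\theta}$, which is zero. The same holds for $\beta$, so $\omega$ is well defined. It is continuous, because the paths chosen for $\theta$ serve for all nearby directions after a short extension along $\partial F$. Thus the closed curve $\theta\mapsto p_\theta-p_{-\theta}$ has winding number zero about the origin. This is impossible for an odd mapping.
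\end{proof}

\begin{proposition}\label{empty}
No pencil has empty centre.
\end{proposition}
\begin{proof}
Otherwise there is a sparse one. Finitely many of its members divide $M$ into surfaces with two boundary curves each. Their Euler characteristics are nonpositive and add up to $\chi(M)$, so at most $|\chi(M)|$ of them are not annuli. Hence, for any $m$, there are members $F_0,\dots,F_m$ in this cyclic order such that the regions between $\partial F_{l-1}$ and $\partial F_l$, $1\leq l\leq m$, are annuli.

For $2\leq j\leq m-2$, Lemma~\ref{twist} gives a proper face $G_j\supset F_j$ which meets $F_0\cup F_m$. Clearly $\dim G_j\geq3$. By Lemma~\ref{cut}~(i), $G_j$ contains no other member. So the faces $G_j$ are different, and $\dim(G_j\cap F_l)\leq1$ for $l\neq j$.

We claim that $G_j$ meets every $F_l$. Since $S(G_j)$ is path connected, $G_j$ meets all of $F_0,\dots,F_j$ or all of $F_j,\dots,F_m$. By symmetry, consider the first case. If $G_j$ missed some $F_l$, then each path in $S(G_j)$ from $F_j$ to $F_0$ would meet $F_1$. So $G_j\cap F_1$ would cut $G_j$, contrary to Lemma~\ref{cut}~(i).

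Let $6\leq j\leq m-2$. By the claim, the face $G_2\cap G_j$ meets $F_2$ and $F_j$. Its skeleton is path connected, so it meets all of $F_3,F_4,F_5$ or all of $F_1,F_0,F_m$. Therefore $G_j$ contains three of the at most twelve extreme points of $G_2$ which lie in these six faces. By Lemma~\ref{few}, three different extreme points lie in at most $c$ common faces. Thus $m-7\leq\binom{12}{3}c$, which is false for large $m$.
\end{proof}

\subsection{Pencils with nonempty centre}
Let $F_1,F_2,\dots$ be a sparse pencil with nonempty centre. By Lemma~\ref{join}, $d=5$, the centre is a point $x$, and $H_{ij}=\aff(F_i\cup F_j)$ is a hyperplane for $i\neq j$. The essential face $D(a,b)$ is defined for any extreme points $a,b$ of two different petals, and it does not contain $x$. Its boundary joins these petals on both sides, so by Lemma~\ref{cyclic}
\begin{equation}\label{meets}
D(a,b)\ \text{meets every petal.}
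\end{equation}

\begin{lemma}\label{strict}
The faces $F_j$ have no edges.
\end{lemma}
\begin{proof}
First let $E$ be an edge of $F_j$ with $x\notin E$, and let $b$ be an endpoint of $E$. Choose an extreme point $a\neq x$ of another member $F_i$, and let $G$ be the smallest face containing $E$ and $a$. By Lemma~\ref{join}~(i) and (F2), $G\cap H_{ij}$ is the triangle $\conv(E\cup\{a\})$. So $x\notin G$ and, as $G\supset D(a,b)$, we have $\dim G=3$. By \eqref{meets}, $G$ meets every petal.

Suppose that $G\cap F_l$ is an edge $E'$ for some $l\neq j$, and let $b'$ be an endpoint of $E'$. The lines of $E$ and $E'$ are skew, so $G\subset H_{jl}$. This is impossible, since $G\supset D(b,b')$. Hence $G\cap F_l$ is an extreme point for each $l\neq j$. Among four such points, two which are opposite in the cyclic order cut $G$. This contradicts Lemma~\ref{cut}~(i).

It follows that no member is a polygon. Now let $[x,b]$ be an edge of $F_j$, and let $i,j,l$ be different. The set $\conv(F_i\cup[x,b])$ is a proper face of $\conv(F_i\cup F_j)=K\cap H_{ij}$. By (F1) it lies in a proper face $G$ of $K$. So $G$ contains the infinitely many faces $D(a,b)$, where $a\neq x$ is an extreme point of $F_i$. By \eqref{meets}, each of them equals $D(b,b')$ for some extreme point $b'$ of $F_l$. Thus $G$ contains infinitely many extreme points of $F_l$, and $G\supset F_i\cup F_l$. This again contradicts Lemma~\ref{cut}~(i).
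\end{proof}

Let $\mathcal D$ be the set of all faces $D(a,b)$. By \eqref{meets} and Lemma~\ref{strict}, each $D\in\mathcal D$ meets the $l$-th petal in exactly one point $p_l(D)$. For $i\neq j$, the mapping $(p_i,p_j)$ is a bijection of $\mathcal D$ onto the product of the two petals.

\begin{lemma}\label{conic}
There exist a parametrization $(D_s)_{s\in\R^2}$ of $\mathcal D$, pairwise independent linear forms $t_1,\dots,t_5\in(\R^2)^*$, and a projective Veronese embedding $\nu$ of the plane $\mathbb P((\R^2)^*\oplus\R)$ in $\mathbb P(\R^6)$ such that
$$p_l(D_s)=\nu(t_l,t_l(s)),\qquad s\in\R^2,\quad 1\leq l\leq5.$$
In particular, $\partial F_1$ is a conic.
\end{lemma}
\begin{proof}
We use homogeneous coordinates, and all indices lie in $\{1,\dots,5\}$. Let $E_l\subset\R^6$ be the span of $F_l$, and let $g_{ij}$ be a linear form with kernel $E_i+E_j$. By Lemma~\ref{cut}~(i), $g_{ij}$ has no zero on the $l$-th petal if $l\notin\{i,j\}$. So it defines a supporting line of $F_l$ at $x$.

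We first show that $F_k$ has only one supporting line at $x$. By symmetry, let $k\neq1$. In the plane $\mathbb P(\R^6/E_1)$, the spaces $E_2,\dots,E_5$ become different lines $L_2,\dots,L_5$. The $l$-th petal is mapped bijectively onto an open interval $J_l\subset L_l$ which misses the other three lines. The points of $L_l\setminus J_l$ correspond to the supporting lines of $F_l$ at $x$. Each $D\in\mathcal D$ meets $F_1$, so it is mapped into a line. Hence, for different $j,k,l\geq2$, the central projection $L_k\to L_l$ from any point of $J_j$ maps $J_k$ onto $J_l$. It therefore maps an endpoint $z$ of $J_k$ to an endpoint of $J_l$. Since this holds for infinitely many centres, $z\in L_j\cup L_l$. So $z$ lies on at least two of the three lines other than $L_k$. Each of these meets $L_k$ only once, so $J_k$ has only one endpoint, as required.

Let $T_l\subset E_l$ be the two-dimensional subspace spanned by this supporting line. All forms $g_{ij}$ vanish on it. For different $i,j,k$, the forms $g_{jk},g_{ik},g_{ij}$ are, up to nonzero factors, dual to $p_i(D),p_j(D),p_k(D)$. So their common kernel $T$ has dimension three, contains all $T_l$, and equals the sum of any two of them. Moreover, $\spa D$ is a complement of $T$ for each $D\in\mathcal D$, and any three of the $p_l(D)$ form a basis of $\spa D$.

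Fix $D_0\in\mathcal D$, put $f_l=p_l(D_0)$ and choose $e_l\in T_l\setminus\R x$. The vectors $e_l$ are pairwise independent in the plane $T/\R x$. After multiplication by a positive factor, we can write
$$p_l(D)=f_l+t_le_l+\varphi_l(t_l)\,x.$$
Here $t_l=t_l(D)$ runs through $\R$, by the uniqueness of the supporting line, and $\varphi_l$ is a strictly convex function with $\varphi_l(0)=0$. For $l=4,5$, write $f_l=\sum_{i\leq3}c_{li}f_i$. All $c_{li}$ are nonzero. Since $\spa D\cap T=0$, we have
\begin{equation}\label{rel}
p_l(D)=\sum_{i\leq3}c_{li}\,p_i(D),\qquad D\in\mathcal D.
\end{equation}

Use $s=(t_1,t_2)$ as the parameter on $\mathcal D$. Reading \eqref{rel} modulo $x$, we see that all $t_l$ are linear forms in $s$. They are pairwise independent, because the mappings $(p_i,p_j)$ are bijective. It then follows from \eqref{rel} that $\varphi_l(t_l)-\sum_{i\leq3}c_{li}\varphi_i(t_i)$ is linear in $s$. Differentiate this function, in the sense of distributions, along the kernels of three of the four forms. We find that the remaining one of the four convex functions has zero third derivative. So all $\varphi_l$ are quadratic polynomials. Changing the choice of $e_l$, we may suppose that $\varphi_l(t)=t^2$.

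The terms of degree one and two in \eqref{rel} now give
\begin{equation}\label{tensor}
t_l\otimes e_l=\sum_{i\leq3}c_{li}\,t_i\otimes e_i,\qquad
t_l\otimes t_l=\sum_{i\leq3}c_{li}\,t_i\otimes t_i .
\end{equation}
Define a linear mapping $f$ on quadratic forms by $f(t_i^2)=f_i$, $i\leq3$, and a linear mapping $e$ on linear forms by $e(t_i)=e_i$, $i\leq2$. By the second identity, $f(t_l^2)=f_l$ for all $l$. Apply $\mathrm{id}\otimes e$ to the second identity and subtract the result from the first. For $l=4,5$ we obtain
$$t_l\otimes(e_l-e(t_l))=c_{l3}\,t_3\otimes(e_3-e(t_3)).$$
As $t_l$ and $t_3$ are independent, both sides vanish. So $e(t_l)=e_l$ for all $l$, and we can put $\nu(t,r)=f(t^2)+r\,e(t)+r^2x$. This is a Veronese embedding, because $f_1,f_2,f_3,e_1,e_2,x$ is a basis of $\R^6$.
\end{proof}

\begin{proposition}\label{veronese}
If there is a pencil with nonempty centre, then $d=5$ and $K$ is the convex hull of a Veronese surface.
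\end{proposition}
\begin{proof}
Pass to a sparse pencil and use the notation of Lemma~\ref{conic}. By Lemmas~\ref{exist}~(i), \ref{cyclic} and \ref{conic}, every infinite family of essential faces with a common point has a member bounded by a conic. The faces $D_s$ with a given value of $t_1(s)$ have a common point. So all but finitely many of them are bounded by conics, and $\partial D_s$ is a conic for a dense set of $s\in\R^2$.

For such $s$, this conic has the five points $p_l(D_s)$ in common with the conic $t\mapsto\nu(t,t(s))$, so the two coincide. The corresponding lines $\{r=t(s)\}$ are dense among all lines of the projective plane. Hence the image $V$ of $\nu$ lies in $K$, and the faces $D_s$ cover a dense subset of $\partial\conv V$. Thus $\conv V\subset K$ and $\partial\conv V\subset\partial K$, which gives $K=\conv V$.
\end{proof}

\section{Main results}

\begin{theorem}\label{main}
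Let $K\subset\R^d$ be a convex body, $d\geq5$, whose skeleton admits a continuous injection into a closed surface. Then either $K$ is a polytope, or $d=5$ and $K$ is the convex hull of a Veronese surface.
\end{theorem}
\begin{proof}
The skeleton is connected, so we are in the situation of Notation~\ref{standing}. If $K$ is not a polytope, it has infinitely many essential faces by Proposition~\ref{finite}. By Lemma~\ref{exist}~(ii) there is a pencil. Its centre is nonempty by Proposition~\ref{empty}, and Proposition~\ref{veronese} applies.
\end{proof}

\begin{theorem}\label{tight}
Let $f:M\to\R^d$ be a substantial tight topological immersion of a closed connected surface, $d\geq5$. Then either $\conv f(M)$ is a polytope, or $d=5$ and $f$ is a homeomorphism onto a Veronese surface. In both cases the complete graph $K_{d+1}$ embeds in $M$, and \eqref{heawood} holds.
\end{theorem}
\begin{proof}
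Put $K=\conv f(M)$. We recall Kuiper's argument that the preimage of each face is connected. Let $Y\subset M$ be compact, and suppose that $Y\cap\{\ell\circ f\leq0\}$ is connected for each affine $\ell$. If $g\geq0$ on $f(Y)$ is affine, then $Y'=Y\cap\{g\circ f=0\}$ has the same property. Indeed, $Y'\cap\{\ell\circ f\leq0\}$ is the decreasing intersection of the connected compact sets $Y\cap\{(kg+\ell)\circ f\leq0\}$, $k\in\mathbb N$. By (F1), the preimage of any face is reached from $M$ in finitely many such steps.

Each extreme point of $K$ lies in $f(M)$. Its preimage is finite and connected, so it is a point. If $E$ is an edge, then $Y=f^{-1}(E)$ is a continuum which $f$ maps onto $E$ locally injectively. Each point of $Y$ has a compact neighbourhood which embeds in a subinterval of $E$, with its frontier in $Y$ going to the endpoints. Each component of this neighbourhood meets the frontier, so there are at most two components. Hence $Y$ is a compact connected one-dimensional manifold. A locally injective real function on such a manifold is strictly monotone. So each point of $S(K)$ has exactly one preimage, and $f^{-1}:S(K)\to M$ is continuous by the compactness of $M$.

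Now apply Theorem~\ref{main}. If $K$ is a polytope, its graph contains a subdivision of $K_{d+1}$ by Gr\"unbaum's theorem \cite{Gr65}. Otherwise $S(K)$ is a Veronese surface. Then $f^{-1}$ embeds this closed surface in $M$, so it is onto by the invariance of domain. In this case $M$ is the projective plane, which contains $K_6$.
\end{proof}

\begin{remark}
The restriction on $d$ in Theorem~\ref{tight} is sharp for every surface. K\"uhnel \cite{Kh80} proved that, for $d\geq5$, a surface containing $K_{d+1}$ has a substantial tight polyhedral embedding in $\R^d$. Thus, for $d\geq5$, the same surfaces admit substantial tight topological immersions and substantial tight polyhedral embeddings in $\R^d$. The Klein bottle does not contain $K_7$ (see \cite{MT01}), so for it we obtain $d\leq5$, although \eqref{heawood} allows $d=6$.
\end{remark}

\section{Open questions}

\begin{question}
Which convex bodies in $\R^4$ have a skeleton that embeds in a closed surface? Examples are polytopes and products of two plane convex bodies.
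\end{question}

\begin{question}
Let a closed $(k-1)$-connected manifold of dimension $2k$ be topologically embedded in $\R^d$, substantially and tightly in the homological sense of \cite{Ku80}. Is its convex hull a polytope whenever $d>3k+2$? Theorem~\ref{tight} gives a positive answer for $k=1$.
\end{question}

\end{document}
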